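# A Strategy-Independent Cost Model for Linear Logic and the λ-Calculus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the normal form of an untyped λ-term can be computed in time polynomial in the sizes of the input and the output and in the length of the *shortest* β-reduction between them. The algorithm is deterministic and is given neither the reduction nor its length. The same holds for cut-elimination in classical multiplicative exponential proof nets whose conclusions contain no "why not". Consequently, a polynomial bound on the number of steps, in any order and however large the intermediate terms, implies polynomial time. The proof executes the token machine of the geometry of interaction in compressed form.

## Introduction

The complexity of cut-elimination may be measured by counting steps, or by the time a machine needs to find the result. The two measures are not obviously related, because one step may copy an arbitrarily large subproof. Light logics (Girard, 1998; Baillot and Mazza, 2010) control both at once. In the abstract account of Boudes, Mazza and Tortora de Falco (2012), they do so by tying the exponential modalities to a stratification, which allows cuts to be eliminated level by level.

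This leaves a question at the root of the approach. When duplication is unrestricted, can a well-chosen order of reduction hide a superpolynomial amount of work in polynomially many steps? We show that it cannot: *the number of steps bounds the time needed to obtain the result, whatever the order of reduction*.

Write $\|t\|$ for the length of a shortest reduction from a term or net $t$ to its normal form, and $|t|$ for its size. We compute:

- the normal form $u$ of a λ-term $t$ in time polynomial in $|t|+\|t\|+|u|$ (Theorem 12);
- the η-expanded cut-free form of a net $\pi$ with ?-free conclusions in time polynomial in $|\pi|+\|\pi\|$ (Theorem 11).

### Background

*Cost models.* Polynomial simulations are known for particular strategies. These include weak evaluation (Blelloch and Greiner, 1995), head and leftmost reduction (Accattoli and Dal Lago, 2012, 2016), and strong call-by-value (Accattoli, Condoluci and Sacerdoti Coen, 2021). Accattoli (2022) obtained one for a strategy of intuitionistic multiplicative exponential linear logic. To our knowledge, none was known for arbitrary reductions.

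The difference matters. Let $D=\lambda f.\lambda x.f(fx)$, and consider
$$(\lambda g.\,D(D(\cdots(Dg))))\,(\lambda x.x)$$
with $k$ occurrences of $D$. This term normalizes in $3k+1$ steps, while leftmost and innermost reduction both take at least $2^k$. Moreover, no recursive one-step strategy always follows a shortest reduction (Barendregt, 1984, §13.5).

*Optimal reduction.* Lévy (1978) contracts a whole family of redexes in one step. Asperti and Mairson (2001) proved that the cost of normalization is not elementary in the number of such steps. Our theorem therefore cannot be extended from single redexes to families.

### Token machines

We use the token machine of Mackie (1995) and Danos and Regnier (1999), in the form given for λ-terms by Accattoli, Dal Lago and Vanoni (2020). Its runs may be exponentially longer than a shortest reduction, and its tokens exponentially large. In Sect. 1 we show that a short reduction nevertheless gives the run a short hierarchical description, which we call a *tower*.

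We also need runs to be square-free. This property of regular paths goes back to Danos and Regnier (1993), and we prove the version we need by the special-cut argument of Regnier (1992).

### Compressed execution

The central result is Theorem 10: every square-free run that has a small tower can be completed in polynomial time, *without knowing the tower*. The algorithm predicts that the run will repeat a part of its past, and checks the prediction on compressed tokens. It remembers blocks already executed, as in Gosper (1984). A block seldom meets the same token twice, but we show that its tokens fall into polynomially many classes. Within a class they differ in polynomially many subtrees, which the block moves without reading.

The algorithm does not produce a short reduction, and we make no attempt to optimize the degree of the polynomial.

## 1. Token Machines

### 1.1. Linear machines

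We consider finite trees over a ranked alphabet. A *pattern* is a tree whose leaves may be variables, each occurring at most once.

**Definition 1 (Machine, run).** A *machine* is a finite set of rules $l\to r$, where $l,r$ are patterns with the same variables. Their roots are symbols called *states*, and no two left-hand sides have a common instance. Rules apply at the root only.

A *run* is a finite rewriting sequence to whose last tree no rule applies. Its *trace* is the word of its rules, and its *itinerary* is the word of its states.

**Lemma 1.** *Let $C$ be a non-empty word of rules that can be executed on some tree. There are patterns $l_C,r_C$ with the same variables such that $C$ can be executed exactly on the instances $l_C\theta$, with result $r_C\theta$.*

*Call the subtrees $\theta(v)$ the* passengers *of the execution. If $C=C_1C_2$, a node is in a passenger of $C$ iff it is carried by a passenger of $C_1$ and then by a passenger of $C_2$. Its passenger for $C$ is the smaller of these two. Each variable $v$ of $l_C$ determines the corresponding variables $v_1$ of $l_{C_1}$ and $v_2$ of $l_{C_2}$.*

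*Proof.* By induction on the length of $C$. Rename the variables of $r_{C_1}$ and $l_{C_2}$ apart. Since no variable is repeated, their most general common instance is their superposition. Each of its variables lies at or below one variable of each pattern, at the deeper of the two positions. Instantiating $l_{C_1}$ and $r_{C_2}$ accordingly gives $l_C$ and $r_C$. ∎

**Definition 2 (Refinement).** A *homomorphism* $h$ sends each symbol of arity $m$ to a pattern, other than a variable, whose variables are $X_1,\dots,X_m$ from left to right. It extends to trees and patterns by substitution.

A run $\rho$ *refines* a run $\rho'$ of another machine along $h$ if:

- for each rule $l\to r$ used by $\rho'$, a fixed non-empty word of rules rewrites $h(l)$ to $h(r)$, the variables being treated as constants;
- $\rho$ is obtained from $\rho'$ by applying $h$ and replacing each step with its word.

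**Definition 3 (Tower).** A *tower of size $s$* for $\rho_0$ is a sequence of runs $\rho_0,\dots,\rho_n$ with $n<s$, where $\rho_k$ refines $\rho_{k+1}$ along $h_k$, such that:

- each run involves at most $s$ symbols and $s$ rules;
- the patterns of these rules and the images of these symbols have size at most $s$;
- the simulating words have length at most $s$;
- $\rho_n$ has at most $s$ steps, and its trees have size at most $s$.

In both machines below, the arguments of a state are a list $L$ of trees, called the *log*, followed by a *tape* $T$. A tape is a list ending in a constant nil. Its items are unary symbols, or trees $E$ attached by a binary constructor. We write tapes by juxtaposition and omit nil. There is also a constant $\star$.

States come in pairs $e^\downarrow,e^\uparrow$ and in, out. The *mirror* of a rule is obtained by reversing it and replacing each state with its partner. Each displayed rule comes with its mirror.

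### 1.2. Proof nets

By *net* we mean a DR-net of Boudes, Mazza and Tortora de Falco (2012, Sects. 1.3–1.4), with no stratification condition. The links are axiom, cut, $1,\bot,\otimes$, ⅋, §, $!$, $?$, $\flat$ and pax. A $\flat$ link leads through zero or more auxiliary doors of boxes (the pax links) to a $?$ link, which has arbitrary arity. A switching keeps one premise of each ⅋ and $?$ link and collapses the outermost boxes. All switchings of the net, and of the contents of its boxes, are acyclic.

The reduction steps are the usual axiom, multiplicative and paragraph steps, and the exponential step. The last applies to a box cut against a $?$ link. For each $\flat$ link $x$ above that link, it cuts a copy of the contents of the box against the premise of $x$. The auxiliary conclusions of the copies are routed to their original $?$ links. Every cut is reducible, and reduction preserves nets, terminates and is confluent.

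The machine of a net has states $e^\downarrow,e^\uparrow$ for each edge $e$ other than the conclusions of $\flat$ and pax links. The log has one entry for each box containing $e$, outermost first.

| Link | Rule |
|---|---|
| axiom with conclusions $e,e'$ | $e^\uparrow(L;T)\to e'^\downarrow(L;T)$ |
| cut with premises $e,e'$ | $e^\downarrow(L;T)\to e'^\uparrow(L;T)$ |
| $\otimes$, ⅋ or § with $j$-th premise $e$ and conclusion $e'$ | $e^\downarrow(L;T)\to e'^\downarrow(L;j\,T)$ |
| $!$ with premise $e$ and conclusion $e'$ | $e^\downarrow(L,E;T)\to e'^\downarrow(L;E\,T)$ |
| $\flat$ link $x$ with premise $e$, above a $?$ link with conclusion $e'$ | $e^\downarrow(L,L';T)\to e'^\downarrow(L;\hat x(L')\,T)$ |
| conclusion $e$ of the net | $e^\downarrow(T)\to\mathrm{out}_e(T)$ |

The symbol $\hat x$ has one argument for each box left on the way from $x$ to its $?$ link.

Suppose that the conclusions of $\pi$ contain no $?$ and have total size $m$. An atom occurrence $a$ in a conclusion $e$ determines a tape $T_a$, which lists the branches leading to $a$, with an item $\star$ for each $!$. The *query* $\rho_\pi(a)$ is the computation starting from $\mathrm{in}_e(T_a)$.

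If $\pi$ is cut-free, this computation climbs to an axiom and descends to $\mathrm{out}_{e'}(T_{a'})$. Here $a'$ is the atom linked to $a$ in the η-expansion of $\pi$.

**Lemma 2.** *If $\pi\to\pi'$, then $\rho_\pi(a)$ is a run which refines $\rho_{\pi'}(a)$ and has the same last tree. It has a tower of size $O(\|\pi\|+m)$.*

*Proof.* Each edge and each $\flat$ link of $\pi'$ has an *origin* in $\pi$. In an axiom step, we take the origin of the merged edge to be the other premise of the cut. Two edges are called *erased*: the conclusions of the axiom in an axiom step, and the premises of the cut otherwise.

Let $h$ send each symbol to that of its origin, with the same arguments, except in the copies made by an exponential step. Consider an edge $e'$ in the copy made for $x$. Its log splits as $L_1,L_2,L_3$, corresponding to the boxes around the cut, those between the cut and $x$, and those inside the copy. Put
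$$h\big(e'^{\downarrow}(L_1,L_2,L_3;T)\big)=e^{\downarrow}(L_1,\hat x(L_2),L_3;T),\tag{1}$$
and likewise for $\uparrow$. For a $\flat$ link $y'$ of that copy whose $?$ link is outside the copy, put
$$h\big(\hat y'(L_1,L_2,L_3)\big)=\hat y(L_1,\hat x(L_2),L_3),\tag{2}$$
where $L_1$ now lists the boxes between that $?$ link and the cut.

The rule of a newly created cut is simulated by three rules: down to the old cut, across it, and up. In the exponential case the arguments evolve as
$$(L_1,L_2;T)\to(L_1;\hat x(L_2)T)\to(L_1;\hat x(L_2)T)\to(L_1,\hat x(L_2);T),$$
in agreement with (1). After an axiom step, the rule at the lower end of the merged edge also takes three rules. Every other rule is simulated by its origin. Thus the only states inserted in a simulation are those of the two erased edges.

Since $h$ fixes the first and last trees of a query, induction along a reduction to cut-free form proves the first assertion.

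Now take the queries along a shortest reduction. The last has $O(m)$ steps and trees of size $O(m)$. Each step backwards increases the number of visited edges by at most two, and their maximal depth by at most one. There are $O(1)$ used rules per visited edge, and every symbol $\hat x$ in a query is introduced by a rule of that query. This gives the bounds of Definition 3. ∎

### 1.3. λ-terms

We may assume terms closed, by abstracting their free variables. The machine of a term has states $v^\downarrow,v^\uparrow$ for each node $v$ of its syntax tree. The log has one entry for each argument edge on the path from the root to $v$. There is a unary tape symbol $\bullet$.

| Node | Rule |
|---|---|
| application $v$ with function $f$ | $v^\downarrow(L;T)\to f^\downarrow(L;\bullet T)$ |
| application with function $f$ and argument $a$ | $f^\uparrow(L;E\,T)\to a^\downarrow(L,E;T)$ |
| abstraction $b$ with body $v$ | $b^\downarrow(L;\bullet T)\to v^\downarrow(L;T)$ |
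| variable occurrence $x$ with binder $b$ | $x^\downarrow(L,L';T)\to b^\uparrow(L;\hat x(L')\,T)$ |
| root $v$ | $\mathrm{in}(T)\to v^\downarrow(T)$ |

**Lemma 3.** *For each β-step $t\to t'$ there is an injective homomorphism $h$ under which each rule of $t'$ is simulated by one to five rules of $t$.*

*Proof.* Let the redex be $R=(\lambda x.M)N$, with abstraction node $b$ and occurrences $x_i$ of $x$. Call $R$, $b$ and the $x_i$ *erased*. Each node of $t'$ has a non-erased origin in $t$.

Define $h$ by (1) on the states of the copy of $N$ replacing $x_i$, using $\hat x_i$. Define it by (2) on the variable occurrences of that copy which are bound outside it. Here $L_2$ lists the argument edges between $b$ and $x_i$. Every other symbol goes to that of its origin. The origin, together with the inserted $\hat x_i$ if there is one, determines the symbol. Hence $h$ is injective.

Each rule is simulated by the corresponding rule at the origin, except that a child position may now be occupied by $R$ or by some $x_i$. These are crossed by the detours
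$$R^\downarrow(L_1;T)\to b^\downarrow(L_1;\bullet T)\to M^\downarrow(L_1;T),$$
$$x_i^\downarrow(L_1,L_2;T)\to b^\uparrow(L_1;\hat x_i(L_2)T)\to N^\downarrow(L_1,\hat x_i(L_2);T),$$
or by their mirrors. Two detours are needed only when $M=x$, or at an application $x_ix_j$. In every case, the inserted states are erased and pairwise distinct. ∎

Let $u$ be a normal term. A *component* of $u$ is its root or an argument node.

**Lemma 4 (Queries).** *For each term $t$ with normal form $u$ there are pairwise distinct lists of tape items $A_t(\nu)$, indexed by the components of $u$, with the following properties. The list of the root is empty. Let*
$$\nu=\lambda x_1\dots x_p.\,yN_1\cdots N_q,$$
*where $y$ is the $i$-th variable abstracted at the component $\mu$. For $k\le p$, let the* query *$\rho_t(\nu,k)$ start from $\mathrm{in}(A_t(\nu)\,\bullet^k)$. Then:*

1. *If $k<p$, the query stops at an abstraction.*
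2. *If $k=p$, it stops at $\mathrm{out}(A_t(\mu)\,\bullet^{i-1}E\,\bullet^q)$ for some tree $E$, and*
$$A_t(N_j)=A_t(\mu)\,\bullet^{i-1}E\,\bullet^{j-1}\star.$$
3. *If $t\to t'$, then $\rho_t(\nu,k)$ refines $\rho_{t'}(\nu,k)$.*
4. *The query has a tower of size $O((\|t\|+|u|)^2)$.*

*Proof.* First let $t=u$. We show by induction on the depth of $\nu$ that, for every $T$,
$$\mathrm{in}(A_u(\nu)\,T)\to^*\nu^\downarrow(\star,\dots,\star;T).\tag{3}$$
This is clear at the root. Put $E=\hat y(\star,\dots,\star)$. The variable rule, followed by $i-1$ upward steps and the mirror of (3) for $\mu$, gives
$$y^\downarrow(\star,\dots,\star;T)\to^*\mathrm{out}(A_u(\mu)\,\bullet^{i-1}E\,T).\tag{4}$$
Points 1 and 2 follow from (3) and (4), the formula in point 2 being the definition of $A_u(N_j)$. The mirror of (4), with tape $\bullet^{j-1}\star\,T$ in place of $T$, continues into $N_j$ and gives (3) for it. These runs have $O(|u|^2)$ steps and trees of size $O(|u|^2)$. The lists are distinct because $\hat y$ and $j$ determine $N_j$.

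For general $t$, we again use induction on the depth of $\nu$, simultaneously for all terms with normal form $u$. By confluence, this set is closed under reduction. The induction hypothesis is that $h(A_{t'}(\nu))=A_t(\nu)$ for every step $t\to t'$.

Lemma 3 transports the query on $u$ backwards along any reduction. The result is a run, because $h$ preserves both forms of last tree: an out state, and an abstraction with empty tape. This gives point 1, the shape of the output in point 2, and point 3. By point 3 the trees $E$ correspond under $h$, so defining $A_t(N_j)$ as in point 2 preserves the hypothesis. The lists are distinct by injectivity.

For point 4, fix a shortest reduction $t=t_0\to\dots\to t_n=u$. Let $V_n$ consist of all nodes of $u$. Let $V_r$ consist of the origins of $V_{r+1}$, the $x_i$ whose copies meet $V_{r+1}$, and the nodes $R,b$ if the contractum meets $V_{r+1}$. Each $V_r$ is closed under taking parents, and contains every node mentioned in a query on $t_r$.

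Each step backwards adds at most two non-variable nodes. Hence $|V_r|\le 2(|u|+2n)+1$. This also bounds the lengths of the logs, and there are $O(|V_r|)$ rules between nodes of $V_r$. The bounds of Definition 3 follow. ∎

### 1.4. Square-freeness

A *square* is a word $ww$ with $w$ non-empty.

**Proposition 5.** *The itinerary of a query, on a net or on a term, contains no square. Hence neither does its trace.*

*Proof.* Take a shortest square $ww$ over all queries. Each state of $w$ has a predecessor and a successor in $w$, read cyclically. In particular, $w$ contains no in or out state. We first find a reduction step such that

(∗) $w$ contains an erased state, and enters or leaves the copied part, if any, only through its principal door or its root.

*Nets.* From any edge visited by $w$, the descending path is also visited, and ends at a cut crossed by $w$. To see this, follow successors from $e^\downarrow$, or predecessors from $e^\uparrow$. If some crossed cut is not exponential, it satisfies (∗).

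Otherwise, consider the crossed cuts of least depth. If one of them fails (∗), then $w$ uses an auxiliary door of its box. The descending path from that door stays at the same depth, and reaches the $?$ side of a cut of the same collection. If they all failed (∗), we would obtain a directed cycle made of descending paths and passages from a cut to its box. A simple such cycle uses at most one premise of each ⅋ and $?$ link. It therefore lies in a switching, which is impossible.

*Terms.* Take a visited node nearest to the root. Its parent $P$ is not visited, so $w$ passes between this node and its sibling. Thus $P$ is an application whose function is visited.

Whenever an application is visited, so is its function. Whenever a variable is visited, so is its binder. Following function edges from $P$, we cannot reach a variable, since it would be bound above $P$. We therefore reach a visited abstraction, belonging to a redex $(\lambda x.M)N$. The free variables of $N$ are bound above $P$, so they are not visited. This redex satisfies (∗).

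*Shortening the square.* Perform the chosen step. By Lemma 2 or Lemma 4, our query refines a query of the reduct. Deleting the erased states from $ww$ gives $\tilde w\tilde w$, the word of origins of a factor $w_1w_2$ of the new itinerary, with $|w_1|=|w_2|<|w|$. The word $\tilde w$ is non-empty, because a sequence of consecutive erased states has no repetition. We show that $w_1=w_2$.

A non-erased state outside the copied part has only one residue. Consider a position of $w$ inside that part. By (∗), a stay in the copied part is preceded and followed by fixed sequences of states. For terms these are $x_i^\downarrow b^\uparrow$ and $b^\downarrow x_i^\uparrow$. For nets they run through the premise of a $\flat$ link and the two premises of the cut. The outermost state of either sequence *names* the copy in which the stay takes place.

At least one of the two naming states of our stay lies within $w$. Otherwise $w$ would contain no naming state at all. This is impossible: $w$ has states both inside and outside the copied part, so, read cyclically, it contains an entrance.

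The letters of $w$ therefore determine the copy, which is the same in $w_1$ and $w_2$. Thus $w_1w_2$ is a shorter square, a contradiction. ∎

## 2. A Compressed Execution of Token Machines

Throughout this section, $\rho$ is a run with square-free trace and a tower $\rho=\rho_0,\dots,\rho_n$ of size $s$. The algorithms are given the machine of $\rho$ and, until the end of Sect. 2.4, the number $s$. The tower is used only in the analysis.

### 2.1. Compressed words

A *straight-line program* (SLP) is an acyclic grammar with one production, $C\to C_1C_2$ or $C\to a$, for each nonterminal. We identify a nonterminal with its word, and write $g(w)$ for the least size of an SLP for $w$. Positions are written in binary.

The *LZ factorization* of a word is formed from left to right. Each factor is either a new letter, or the longest prefix of the remainder that occurs in the preceding part.

**Proposition 6.**

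1. (Plandowski, 1994; Karpinski, Rytter and Shinohara, 1997.) *Given SLPs for two words, one can decide in polynomial time whether they are equal, and whether one occurs in the other.*
2. (Rytter, 2003.) *The LZ factorization of $w$ has $z=O(g(w))$ factors. From their lengths and earlier positions, an SLP of size $O(z\log|w|)$ can be built in time polynomial in $z+\log|w|$.* ∎

Lengths, concatenations and factors are computable directly. In an SLP of height $H$, extracting a factor adds $O(H)$ productions and does not increase the height.

With binary search, point 1 gives first mismatches, leftmost occurrences and the LZ factorization in polynomial time. By point 2, any SLP for $w$ can therefore be *recompressed* in polynomial time to size $O(g(w)\log|w|)$.

We spell a tree $f(\tau_1,\dots,\tau_m)$ as the word
$$f^0\,\tau_1\,f^1\cdots\tau_m\,f^m.$$
No spelling is a proper prefix of another, and subtrees are intervals. The end of the subtree starting at a given position is computable in polynomial time. For $m>0$, give $f^0$ weight $1$ and $f^m$ weight $-1$, give all other letters weight $0$, and search using the total and least prefix weight of each nonterminal. In particular, one machine step on a compressed tree takes polynomial time.

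**Lemma 7.** *All factors of the trace of $\rho$, and all trees of $\rho$, have SLPs of size polynomial in $s$.*

*Proof.* For the trace, take a nonterminal for each rule of each $\rho_k$, and expand it into its simulating word. Then extract the required factor.

A tree of $\rho$ is obtained from a tree of $\rho_n$ by $O(s^2)$ operations, each of which applies some $h_k$ or a rule of some $\rho_k$. Since $h_k$ preserves the order of arguments, it acts on spellings by replacing letters with words of length $O(s)$. A rule replaces a spelling with a concatenation of $O(s)$ letters and factors of that spelling. On an SLP of height $H$, either operation adds $O(s)$ to the height and $O(sH+s^2)$ productions. The total is polynomial. ∎

We recompress every tree and every factor of the trace as soon as it is computed. By Lemma 7, their representations stay polynomial.

### 2.2. Blocks and classes

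Each step of $\rho_k$ expands into an interval of steps of $\rho$, called a *block of level $k$*. Its *kind* is the pair formed by $k$ and the rule $l\to r$ of that step.

Put $H_k=h_0\circ\dots\circ h_{k-1}$. All blocks of a given kind are instances of the same rewriting sequence $H_k(l)\to^*H_k(r)$. The at most $s$ trees substituted for the variables are the *parameters* of the block. We regard the whole run as a block of level $n+1$, with no parameters.

A block of positive level consists of at most $s$ blocks of the level below. In each of these, every parameter of the larger block lies inside a parameter. Indeed, the simulation in Definition 2 treats variables as constants, so they can only occur in the trees substituted into the simulating rules.

**Definition 4 (Class).** Let $I$ be a non-empty interval of steps, and let $B$ be the block of least level containing it. The *class* of $I$ is the kind of $B$ together with the offset of $I$ in $B$. The *parameters* of $I$ are those of $B$.

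If $C$ is a factor of the trace, a variable of $l_C$ is *relevant* if its passenger contains a parameter in some occurrence of $C$.

Put $\kappa=2s^3$.

**Lemma 8.** *Let $C$ be a non-empty factor of the trace.*

1. *The occurrences of $C$ fall into at most $\kappa$ classes.*
2. *For each class there is a pattern $Q$, an instance of $l_C$ with at most $s$ variables, such that every occurrence in the class starts from $Q$ instantiated with its parameters.*
3. *At most $\kappa s$ variables of $l_C$ are relevant.*
4. *If $C=C_1C_2$ and $v$ is relevant, then so are the variables $v_1,v_2$ of Lemma 1.*

*Proof.* There are at most $s^2+1$ kinds. At level $0$ there is only one offset. At a positive level, the occurrence crosses one of fewer than $s$ boundaries between the sub-blocks of $B$.

Suppose that two different offsets cross the same boundary in blocks of the same kind. The word of that kind then contains two occurrences of $C$ at a distance $d<|C|$, hence a square of length $2d$. This is excluded, which proves point 1.

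For point 2, take the pattern $Q$ found at the given offset in $H_k(l)\to^*H_k(r)$. The word $C$ can be executed on $Q$ with its variables treated as constants, so $Q$ is an instance of $l_C$. In particular, each parameter lies in a passenger whose variable is determined by the class. This gives point 3.

For point 4, take an occurrence in which the passenger of $v$ contains a parameter $P$. In the induced occurrence of $C_i$, the tree $P$ lies inside a parameter, which lies inside a passenger. That passenger contains $P$, so it is the passenger of $v_i$. ∎

The pattern $l_C$ may have exponentially many variables. We never compute it. Points 3 and 4 allow us to explore only the part we need.

### 2.3. Executing a compressed word

**Definition 5 (Example, match).** An *example* for $C$ is the pair $(\alpha,\beta)$ of trees at the start and the end of an occurrence of $C$ in $\rho$. A *match* of a tree $\tau$ with this example presents $\tau$ as the result of replacing at most $s$ passengers of $\alpha$ by other trees.

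By Lemma 1, a match shows that $C$ can be executed on $\tau$. The result $\tau'$ is obtained by making the same replacements in $\beta$. We store a match as the intervals concerned in $\alpha,\beta,\tau$ and $\tau'$. Outside these intervals, positions of $\tau$ and $\alpha$ correspond by known shifts, as do those of $\tau'$ and $\beta$. This correspondence preserves the variables of passengers.

**Lemma 9 (Execution).** *Given a tree $\tau$ of $\rho$ and a word of rules, both as SLPs, one can compute the longest prefix of the word executable on $\tau$, and the resulting tree. The time is polynomial in $s$ and the size of the input.*

*Proof.* We keep a list of examples for each nonterminal, initially empty. An example $(\alpha,\beta)$ for $C\to C_1C_2$ is stored with two matches: one of $\alpha$ with an example for $C_1$, and one of the intermediate tree with an example for $C_2$. There are three procedures.

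**Track** takes an example $(\alpha,\beta)$ and a position $p$ of $\alpha$. It returns the intervals, in $\alpha$ and $\beta$, of the passenger containing $p$. Results are remembered during each outermost call. If $p$ lies in a passenger already found for this example, that passenger is returned. Otherwise the example is *expanded*:

- If $C$ is a single rule, the answer is computed directly.
- If $C\to C_1C_2$, we first locate the passenger of $C_1$ containing $p$. When $p$ is in a replaced interval of the first match, the answer is stored in that match. Otherwise we shift $p$, call Track on the example for $C_1$, and shift the answer back. We then treat the image of $p$ in the same way with the second match. Lemma 1 gives the passenger of $C$.

The outermost call fails as soon as a position lies in no passenger, or some example is expanded more than $\kappa s$ times.

**Match** takes an example $(\alpha,\beta)$ and a tree $\tau$, and compares $\alpha$ with $\tau$ from left to right. At the first mismatch, it calls Track to find the surrounding passenger of $\alpha$. A subtree of $\tau$ starts at the aligned position, because the preceding letters agree. Match records this replacement and resumes after the two subtrees. It fails if Track fails, or if more than $s$ replacements are needed.

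**Exec** takes a nonterminal $C$ and the current tree $\tau$. It calls Match on each stored example for $C$, and on success returns the match and its result. If all fail, the call is *unfolded*:

- A single rule is applied directly, if possible.
- For $C\to C_1C_2$, we call Exec on $C_1$ and then, if $C_1$ was completed, on $C_2$.

An unfolded call that completes $C$ stores a new example and returns the trivial match with it. Any other unfolded call returns the length executed and the tree reached.

Every successful Match is a match in the sense of Definition 5, so Exec is correct. Every tree it produces belongs to $\rho$. It remains to bound the time.

*Track succeeds at every position in the passenger of a relevant variable.* By Lemma 1 and point 4 of Lemma 8, all recursive calls are again at such positions. For a given example, each passenger causes at most one expansion. By point 3, the limit $\kappa s$ is not exceeded.

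*Match succeeds whenever $\tau$ starts an occurrence of $C$ in the class of the example.* By point 2, the trees $\alpha$ and $\tau$ instantiate the same pattern $Q$. Since spellings are prefix-free, the first mismatch lies inside a parameter of $\alpha$, and hence in the passenger of a relevant variable. Track finds that passenger, and the aligned subtree of $\tau$ is the passenger of the same variable. The comparison resumes at corresponding positions of $Q$. Each replacement disposes of at least one parameter, so there are at most $s$.

It follows that no nonterminal receives two examples of the same class. Let the SLP have $G$ nonterminals. By point 1, at most $\kappa G$ unfolded calls complete. The unfolded calls that do not complete form a single chain, so there are at most $G$ of them.

Hence Exec is called $O(\kappa G)$ times. Each call makes at most $\kappa$ calls to Match, each of which makes at most $s+1$ outermost calls to Track. Each of these performs $O(\kappa^2sG)$ expansions. The individual operations take polynomial time by Sect. 2.1. ∎

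### 2.4. Finding the trace

**Theorem 10 (Acceleration).** *There is a deterministic algorithm that takes a machine and an SLP for an initial tree, and has the following property. If the run from that tree has a square-free trace and a tower of size $s$, the algorithm returns an SLP for its last tree, in time polynomial in $s$ and the size of the input.*

*Proof.* Assume first that $s$ is known. We maintain the current tree and the executed part of the trace, in the form $UW$. Here $U$ is a concatenation of *closed phrases* and $W$ is the current phrase. Both start empty. A round proceeds as follows.

1. If no rule applies, stop. Otherwise perform one step and append its rule to $W$.
2. If $W$ does not occur in $U$, close the phrase: append $W$ to $U$ and empty $W$.
3. If instead $W$ occurs in $U$, take the suffix of $U$ following its leftmost occurrence. Execute as much of this suffix as possible by Lemma 9, and append the executed part to $W$.

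Each round takes polynomial time and follows the run. We count the rounds.

Let $z$ be the number of LZ factors of the whole trace. It is polynomial in $s$ by Lemma 7 and Proposition 6. A closed phrase does not occur in the text preceding it, so it cannot lie inside a copied LZ factor. It therefore contains the last letter of some LZ factor. Hence there are at most $z$ closed phrases.

Now fix $U$. Let $W_1,W_2,\dots$ be the successive words searched for in step 3, with leftmost occurrences $O_1,O_2,\dots$ in $U$. Each $O_j$ contains the last letter of a closed phrase, because a closed phrase without its last letter occurs earlier.

The word $W_{j+1}$ extends $W_j$. It does not occur in $U$ at the start of $O_j$, because step 3 continued up to a mismatch or to the end of $U$. Thus $O_{j+1}$ starts strictly later than $O_j$. It begins with an occurrence of $W_j$, which by square-freeness cannot overlap $O_j$. The $O_j$ are therefore disjoint, and there are at most $z$ of them. Altogether there are $O(z^2)$ rounds.

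If $s$ is unknown, try $s=1,2,\dots$, stopping each attempt at the polynomial time bound just proved. A wrong value can cause matches to be missed, but cannot produce a false match. Any attempt that finishes is therefore correct. ∎

## 3. Applications to Time Complexity

### 3.1. The cost of cut-elimination

The size of a net is understood to include the formulas of its conclusions.

**Theorem 11.** *Given a net $\pi$ whose conclusions contain no $?$, the η-expansion of its cut-free form can be computed deterministically in time polynomial in $|\pi|+\|\pi\|$.*

*Proof.* The machine of $\pi$ has polynomial size. By Lemma 2 and Proposition 5, Theorem 10 applies to the query of each atom occurrence, and returns the atom to which it is linked.

These links determine the result. Its other links form the syntax trees of the conclusions. Its boxes have no auxiliary doors, so each contains exactly what lies above its $!$ link. ∎

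The algorithm never reads a cut formula. Types were used only to know that every cut is reducible and that every reduct has a cut-free form. The proof therefore also applies with recursive types, whenever these two properties hold.

### 3.2. The cost of β-reduction

**Theorem 12.** *Given an untyped λ-term $t$ with a normal form $u$, one can compute $u$ deterministically in time polynomial in $|t|+\|t\|+|u|$.*

*Proof.* We reconstruct the components of $u$ from the root, together with their lists $A_t(\nu)$. For a component $\nu$, compute the last tree of $\rho_t(\nu,k)$ for $k=0,1,\dots$, until its state is out. Theorem 10 applies by Lemma 4 and Proposition 5.

By Lemma 4, the first such $k$ is the number of abstractions of $\nu$, and the output tape is
$$A_t(\mu)\,\bullet^{i-1}E\,\bullet^q.$$
This tape has polynomially many items, and $A_t(\mu)$ is empty or ends in $\star$. We can therefore read off $q$, $E$, $i$ and $A_t(\mu)$.

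The component $\mu$ is $\nu$ or one of its ancestors. Their lists are known and pairwise distinct, so equality tests identify $\mu$. This determines the head variable and the number of its arguments. Point 2 of Lemma 4 gives the lists of those arguments. There are $O(|u|)$ queries in all. ∎

The dependence on $|u|$ is necessary for writing the output, which may be exponentially larger than $|t|+\|t\|$. It disappears for decision problems.

### 3.3. Polynomially many steps

Let $\underline w$ be the Scott encoding of a binary word $w$. A term $t$ *decides a language in $f$ steps* if, for every $w$, some reduction of length at most $f(|w|)$ leads from $t\,\underline w$ to the appropriate Boolean. The choice of this reduction need not be computable from $w$ within any time bound.

**Corollary 13 (Invariance).** *Let $f(n)\ge n+2$. A language is decided by a λ-term in $f^{O(1)}$ steps iff it is decided by a deterministic Turing machine in time $f^{O(1)}$. In particular, the languages decided in polynomially many β-steps, in an arbitrary order, are exactly those in $\mathrm P$.*

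*Proof.* One direction is Theorem 12. For the other, λ-terms simulate Turing machines with a polynomial overhead in β-steps (Accattoli and Dal Lago, 2012). ∎

Theorem 11 gives the corresponding soundness principle for linear logic. Represent the Booleans by the two cut-free proofs of $X\otimes X\multimap X\otimes X$ with atomic axioms, under any number of modalities $!$ and §. Any polynomial-time constructible family of nets that reach a Boolean in polynomially many steps decides a language in $\mathrm P$. No stratification, choice of protocol or bound on the intermediate nets is required.
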